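\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ql}{\overline{\mathbb Q}_2}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Moments of 2-Selmer groups]{Moments of 2-Selmer groups of even hyperelliptic curves over function fields}
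\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a global function field with constant field $\F_q$, where $q$ is prime to $2n+2$. Order by height all hyperelliptic curves of genus $n\ge2$ over $K$ with a marked non-Weierstrass point. We prove that the $r$-th moment of the size of the 2-Selmer group is $2^r\prod_{i=1}^r(2^i+1)$, with a power-saving error term, once $q$ exceeds a bound depending only on $n$ and $r$. In particular the average is exactly $6$ and the second moment is $60$. We also obtain the Poonen--Rains distribution when first the height and then $q$ tend to infinity.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A hyperelliptic curve $H$ of genus $n$ with a marked rational non-Weierstrass point $\infty$ is called \emph{even}. In characteristic prime to $2n+2$ it has an equation
\[y^2=x^{2n+2}+c_2x^{2n}+\dots+c_{2n+2}.\]
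Over $\mathbb Q$, Shankar and Wang \cite{SW} proved that the 2-Selmer group $\Sel_2(H)$ of its Jacobian has average size at most $6$.

Let $K$ be the function field of a curve $C$ over $\F_q$. The height of $H$ is the degree of the minimal line bundle $\cF$ with $c_i\in H^0(C,\cF^i)$ for all $i$. Write $\E_{\le d}$ and $\mathbb P_{\le d}$ for the mean and the probability over all even curves of height at most $d$, weighted by $1/|\mathrm{Aut}(H,\infty)|$. Our starting point is the following result.

\begin{theorem}[Dao \cite{Dao}]
If the characteristic exceeds $4n$ and $q$ exceeds an explicit bound depending on $n$, then the upper and lower limits of $\E_{\le d}|\Sel_2(H)|$ as $d\to\infty$ lie between two functions of $q$ that tend to $6$ as $q\to\infty$.
\end{theorem}

Dao obtains the exact value $6$ for the subfamily with squarefree discriminant. Bhargava, Shankar and Wang \cite{BSW} have since proved the upper bound $6$ over every global field of characteristic not $2$, with a slightly different height. They leave the matching lower bound open. The model of Poonen and Rains, shifted by one to account for the class of $\infty-\infty'$, predicts all the moments and the distribution (compare \cite[Conjecture 1.8]{PR}). We prove each predicted moment for all sufficiently large fixed $q$.

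\begin{theorem}\label{main1}
Let $n\ge2$ and $r\ge1$. There are $q_0$ and $\varepsilon>0$, depending only on $n$ and $r$, such that for every $q\ge q_0$ prime to $2n+2$ and every curve $C$ over $\F_q$,
\[\E_{\le d}|\Sel_2(H)|^r=2^r\prod_{i=1}^r(2^i+1)+O(q^{-\varepsilon d})\qquad(d\to\infty).\]
\end{theorem}

\begin{theorem}\label{main2}
Let $n\ge2$ and let $q$ be prime to $2n+2$. If $q$ is large in terms of $n$, then the parity of $\dim\Sel_2(H)$ is equidistributed. Moreover, for every $i\ge0$ and uniformly in $C$,
\[\lim_{q\to\infty}\limsup_{d\to\infty}\Big|\mathbb P_{\le d}\big(\dim\Sel_2(H)=i+1\big)-\prod_{j\ge0}\frac1{1+2^{-j}}\prod_{j=1}^i\frac2{2^j-1}\Big|=0.\]
\end{theorem}

We have not made $q_0$ explicit, and it grows with $r$. So we prove nothing for small $q$, and we do not obtain the exact distribution for any single $q$.

The proof does not count orbits. Its main points, and their sources, are as follows.
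\begin{itemize}
\item We compare the family with a degeneration of it at one place of degree proportional to $d$. The degeneration changes the Selmer condition at that place, and this gives a recursion in $r$. It is one step of the Markov chain known from twist families \cite{SD,KMR}.
\item The comparison is an estimate for Frobenius weights. A Lefschetz argument reduces it to the singularities $x^{2n+2}+t^m$, where only $H^0$ and $H^1$ need to be understood. For $H^0$ we use Janssen's classification \cite{Jan} and the Heisenberg operators of the Weil representation.
\item Combining cohomological cancellation with an exponential bound on complexity is the strategy of \cite{EVW}. Ellenberg--Landesman \cite{EL} and Landesman--Levy \cite{LL} applied it to odd-order Selmer groups in quadratic twist families, through homological stability. We use no stability theorem. Results for all elliptic curves in which $q\to\infty$ first are in \cite{FLR}.
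\end{itemize}

In \S1 we express Selmer groups through double covers of spectral curves. In \S2 we compute monodromy groups. The weight estimate is proved in \S3 and turned into a bound over $\F_q$ in \S4. The theorems are deduced in \S5.

\subsection*{Notations and assumptions}
Put $k=\F_q$, $k_h=\F_{q^h}$, $N=2n+2\ge6$ and $\Gamma=\F_2^r$, and assume $\gcd(q,N)=1$. The curve $C$ is smooth, projective and geometrically connected, of genus $g_C$. Fix a nonempty finite set $S_0$ of places generating $\Pic(C)$.

The constants $B>1$ and $\varepsilon>0$ may change from line to line. They depend only on $n$ and $r$, as do the constants in ``$O(d)$'' and ``bounded''. Other implied constants may depend on $C$, and $d$ is always large in terms of $C,n,r$. A quantity is \emph{negligible} if it is $O(B^dq^{-\varepsilon d})$. Cohomology of spectral and plane curves has coefficients in $\F_2$. Weights refer to $\Ql$-sheaves \cite{Del}.

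\section{Even hyperelliptic curves over function fields}

\subsection{Spectral curves}
For $\cF$ of degree $d$, let $A=A_\cF$ be the affine space of polynomials $f=x^N+c_2x^{N-2}+\dots+c_N$ with $c_i\in H^0(\cF^i)$. The group $\Gm$ acts by $z\cdot(c_i)=(z^ic_i)$. The \emph{spectral curve} $D_f$ is the curve $f=0$ in the total space of $\cF$. For a set $S$ of places, $D_f\setminus S$ denotes its part over $C\setminus S$.

If the discriminant $\Delta(f)$ is nonzero, let $J_f$ be the Jacobian of $y^2=f$ and put $s(f)=|\Sel_2(J_f)|$. The splitting field of $f$ has genus $O(d)$ and there are $O(d)$ bad places, so $s(f)\le B^d$. Let $M_r(d)$ be the mean of $s(f)^r$ over all $\cF\in\Pic^d(C)$ and all such $f\in A_\cF(k)$.

We use Newton's lemma in the following form. Let a domain $R$ be henselian along $(a)$, and let $f_1\equiv f\bmod a\Delta(f)^2$ be monic polynomials with $\Delta(f)\neq0$. Then there is a unique isomorphism $R[x]/f_1\to R[x]/f$ that fixes $x$ modulo $a\Delta(f)$.

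\subsection{2-Selmer groups and double covers}
Let $L=K[x]/f$ and $M=\ker(\Nm\colon\mathrm{Res}_{L/K}\mu_2\to\mu_2)$. Geometrically, $M$ is the space of even vectors in $\F_2^N$. We recall the following from \cite{PS}.
\begin{itemize}
\item $J_f[2]=M/\mu_2$, and the dot product induces the Weil pairing.
\item $H^1(K,M)$ consists of the pairs $(g,y)\in L^\times\times K^\times$ with $\Nm g=y^2$, modulo the pairs $(z^2,\Nm z)$. These are double covers with a trivialization of the norm.
\item The Kummer class of a degree zero divisor $\sum n_PP$, avoiding infinity and the Weierstrass points, lifts to a pair with $g=\prod(x(P)-x)^{n_P}$.
\end{itemize}
The same holds over each $K_w$. By \cite[\S4]{PR}, the theta group of twice the principal polarization defines quadratic forms $Q_w$ on $H^1(K_w,J_f[2])$ refining the Tate pairings. They vanish on Kummer classes, and $\sum_wQ_w$ vanishes on global classes.

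Call $(g,y)$ \emph{even at $w$} if $g$ has even valuation at every place above $w$.

\begin{lemma}\label{kummer}
If $D_f$ is smooth above $w$, then the even classes map onto the Kummer image in $H^1(K_w,J_f[2])$.
\end{lemma}
\begin{proof}
The surface $y^2=f$ over $\mathcal O_w$ is regular. Let $Z$ be a horizontal prime divisor on it, generically disjoint from $y=0$, and let $g\in\mathcal O_w[x]$ be a primitive equation of its direct image. By the projection formula, the valuation of $g$ at a point of $D_f$ is twice the intersection number of $Z$ with $y=0$ there. So Kummer classes lift to even classes. Conversely, even classes are mutually orthogonal, since Hilbert symbols of units vanish, and the Kummer image is its own annihilator.
\end{proof}

Let $S\supset S_0$ and let $D_f$ be smooth outside $S$. Define $s_S(f)$ to be $2^{-|S|}$ times the number of classes in $H^1(K,M)$ that are even outside $S$ and map to Kummer classes at $S$. Let $\sq_S(f)$ be the number of $w\notin S$ at which $f\bmod w$ is a square. If $J_f[2](K)=0$, then
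\begin{equation}\label{sS}
s_S(f)=2^{\sq_S(f)}s(f).
\end{equation}
Indeed, a Selmer class lifts to $M$ by the Hasse principle for the Brauer group. The lift can be made even outside $S$ because $\Pic(C\setminus S)=0$. Two such lifts differ by a class in $K^\times/K^{\times2}$ with odd valuation only at $S$ and at the places where $f$ is a square.

Now suppose that $f\bmod v$ has $N$ distinct roots in $k_v$, and order them. Put $\kappa=(1,1,0,\dots,0)\in M$. Let $\Sel^\kappa$ be the group of classes in $H^1(K,J_f[2])$ that are Kummer outside $v$ and whose ramification at $v$ is $\ram(\alpha)\kappa$, with $\ram(\alpha)\in\F_2$. Let $\beta_v$ be a local class with ramification $\kappa$ and $Q_v(\beta_v)=0$. Define a linear form on $\Sel^\kappa$ by
\[\lambda(\alpha)=\big\la(\alpha_v-\ram(\alpha)\beta_v)(\mathrm{Frob}_v),\kappa\big\ra.\]
Put $\chi(f)=1$ if $\lambda$ vanishes on $\Sel_2(J_f)$, and $\chi(f)=0$ otherwise. This depends on $v$ and the ordering, but not on $\beta_v$.

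\begin{lemma}\label{markov}
For every nonzero $(\gamma,\xi)\in\Gamma\oplus\Gamma^*$,
\[\sum_{\alpha\in\Sel^\kappa\otimes\Gamma,\ \ram(\alpha)=\gamma}(-1)^{\xi(\lambda(\alpha))}=\chi(f)s(f)^r.\]
\end{lemma}
\begin{proof}
By Poitou--Tate duality, $\Sel^\kappa$ contains a class ramified at $v$ if and only if $\chi(f)=1$. If $\chi(f)=0$, the sum is therefore empty or the sum of a nontrivial character. If $\chi(f)=1$, every ramified $\alpha\in\Sel^\kappa$ satisfies $Q_v(\alpha_v)=0$ by reciprocity. Since $Q_v$ also vanishes on $\beta_v$ and on $\alpha_v-\beta_v$, these two classes are orthogonal. Hence $\lambda=0$, and the sum has $s(f)^r$ terms equal to $1$.
\end{proof}

\subsection{Types}
A \emph{type} $\sigma$ is a finite set $S\supset S_0$ together with, for each $w\in S$, a residue class of polynomials modulo $w^{2o_w+3}$ whose discriminant has order $o_w$. Put $E_\sigma=\sum(2o_w+3)w$. We say that $f$ \emph{has type $\sigma$}, written $f\in\sigma$, if $f\equiv\sigma\bmod E_\sigma$ and $D_f$ is smooth outside $S$. Newton's lemma identifies the completions above $S$ of all these $D_f$.

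For a number $z$ put $c_z(\sigma)=\prod_{w\in S\setminus S_0}c_w$. Here $c_w=1$ if $D_f$ is singular above $w$, $c_w=1-z$ if it is smooth above $w$ and $f\bmod w$ is a square, and $c_w=0$ otherwise. For every $f$ with $\Delta(f)\ne0$,
\begin{equation}\label{sieve}
\sum_{\sigma\ni f}c_z(\sigma)z^{\sq_S(f)}=1.
\end{equation}
Note that $c_w\ne0$ implies $o_w\ge2$.

\begin{lemma}\label{exc}
Let $0<\eta'\le1/2$. Call $f$ \emph{exceptional} if $\Delta(f)=0$, or $\dv\Delta(f)\ge2E$ for some effective $E$ of degree at least $\eta'd$, or the geometric Galois group of $f$ is not $\mathfrak S_N$. The proportion of exceptional $f\in A(k)$ is $O(B^dq^{-\eta'd/N})$.
\end{lemma}
\begin{proof}
As a polynomial in $c_N$, the discriminant has degree $N-1$ and unit leading coefficient. This disposes of $\Delta=0$. It also shows that the condition $\ord\Delta\ge2b$ has codimension at least $2b/N$ in the space of jets at a point. For $b\geq1$ the codimension is also at least $2$, because the discriminant is a reduced polynomial.

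Let $b=\lceil\eta'd\rceil$ and fix $\cM$ of degree $N(N-1)d-b+g_C$. In the second case $a^2=a'\Delta(f)$ for some $0\ne a\in H^0(\cM)$ and some section $a'$. By B\'ezout, the closure of the set of $f\in A(\bar k)$ for which this equation is soluble has total degree at most $B^d$.

For such $f$ we have $\dv\Delta\ge2\sum b_iy_i$ with $\sum b_i=b-g_C$, and the jets along this divisor are independent. So the set has codimension at least the minimum of $\sum\max(1,2b_i/N-1)$, which is at least $(b-g_C)/N$. A variety has at most $\deg\cdot q^{\dim}$ rational points, which settles this case.

Finally, the reductions of $f$ at the places of degree $\lfloor d/2\rfloor$ are pairwise independent. By Chebyshev's inequality, all separable factorization patterns occur, except with probability $O(dq^{-d/2})$. The Galois group is then $\mathfrak S_N$. A simple zero of $\Delta$ puts a transposition in the geometric Galois group, which is normal.
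\end{proof}

\section{Monodromy of plane curves}

\subsection{Invariants of transvections}
Let $V$ be a finite $\F_2$-vector space with a quadratic form $Q$, whose polar form $\la\,,\ra$ may be degenerate. A \emph{root} is a vector $\delta$ outside the radical with $Q(\delta)=1$. Let $X$ be a finite set with a free action of $V\otimes\Gamma$ and a pairing $X\times V\to\Gamma$, linear in $V$, such that
\[\la\alpha+\delta'\otimes\gamma,\delta\ra=\la\alpha,\delta\ra+\la\delta',\delta\ra\gamma.\]
Put $T_\delta\alpha=\alpha+\delta\otimes\la\alpha,\delta\ra$. Let $W$ be the space of functions on $X$ with values in a field of characteristic zero.

Give $\Gamma\oplus\Gamma^*$ its standard symplectic form $[\,,]$. For $u=(\gamma,\xi)$ put
\[R(\delta,u)\phi(\alpha)=(-1)^{\xi\la\alpha,\delta\ra+Q(\delta)\xi(\gamma)}\phi(\alpha+\delta\otimes\gamma).\]
Direct computation shows that $R(\delta,u)$ is multiplicative in $\delta$, that $R(\delta,u)$ and $R(\delta',u')$ commute up to $(-1)^{\la\delta,\delta'\ra[u,u']}$, and that
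\begin{equation}\label{heis}
R(\delta,u)R(\delta,u')=(-1)^{Q(\delta)[u,u']}R(\delta,u+u').
\end{equation}
So $V\otimes U$ acts on $W$ for every isotropic subspace $U$.

\begin{lemma}\label{inv}
If the rank of $\la\,,\ra$ is large in terms of $r$, then the subspace of $W$ fixed by $T_\delta$ for all roots $\delta$ is $\bigoplus_\Lambda W^{V\otimes\Lambda}$, where $\Lambda$ runs over the Lagrangians of $\Gamma\oplus\Gamma^*$.
\end{lemma}
\begin{proof}
We may take real coefficients. For a root $\delta$ we have $T_\delta=2^{-r}\sum_uR(\delta,u)$. With \eqref{heis}, this shows that $T_\delta$ fixes $W^{V\otimes\Lambda}$.

Let $\Pi_U$ be the orthogonal projector onto $W^{V\otimes U}$, and let $o(1)$ refer to large rank. If $[u,u']=1$, then $\Pi_uR(\delta,u')\Pi_u=0$ unless $\delta$ is radical. So $\|\Pi_u\Pi_{u'}\|=o(1)$, and the sum over $\Lambda$ is direct.

The bound for Gauss sums shows that the mean of $R(\delta,u)$ over the roots is $\Pi_u+o(1)$. Hence a fixed unit vector $\phi$ satisfies $\sum_u\Pi_u\phi=2^r\phi+o(1)$. Applying $\Pi_U$ gives
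\[(2^r-|U|)\Pi_U\phi=\sum_{u\in U^\perp\setminus U}\Pi_{U+\F_2u}\phi+o(1).\]
If $\Pi_\Lambda\phi=0$ for all $\Lambda$, descending induction on $U$ gives $\phi=\Pi_0\phi=o(1)$, which is absurd.
\end{proof}

\subsection{Three families}
Consider ternary forms $F(x,t,z)=x^N+\sum_{i\ge2}F_i(t,z)x^{N-i}$ of degree $N$. Call $F$ \emph{admissible} if it defines a smooth curve and both $\varphi(x)=F(x,1,0)$ and $F(x,0,1)$ are separable. Over an algebraically closed field, for admissible $F$ and large $m$, we use three affine spaces of curves $D\subset P$.
\begin{itemize}
\item $\cB_m$ consists of the triples $(\mu,\nu,g)$, where $g$ is a combination of the monomials $x^it^l$ with $i\le N-2$, $i+l>N$ and $im+lN<mN$. The curve is $F(x,\mu^2t,\nu^2)+g+t^m=0$ in $P=\{t\ne0\}\subset\A^2$.
\item $\cB_m^0$ is the hyperplane $\nu=0$ in $\cB_m$.
\item $\cB_\varphi$ consists of all the forms $F$ with the given $\varphi$. The curve is $D_F\colon F(x,t,1)=0$ in $P=\A^2$.
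\end{itemize}

We quote the following consequence of Janssen's classification \cite{Jan}. Let a set span an $\F_2$-space with a nonzero alternating form, and suppose it is a single orbit under the group generated by its transvections. Then it is the set of all non-radical vectors, or the set of roots of a quadratic form, or else the group induced modulo the radical is a symmetric group in which the transvections are transpositions.

\begin{proposition}\label{mono}
In each family, the vanishing cycles of the nodes in $P$ span the annihilator of $H^1(P)$ in $H^1_c(D)$. They are all its non-radical vectors, or all the roots of a quadratic form on it.
\end{proposition}
\begin{proof}
In each family we may add to the equation a fixed unit times any polynomial of degree at most $4$. So the total space is an affine bundle over $P$, and the discriminant is irreducible. Its generic member has one node and, by Bertini, is irreducible.

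The compactified curves are smooth at infinity. The only other divisors where they or their punctures degenerate are $\nu=0$ in $\cB_m$ and $\mu=0$ in $\cB_m^0$. In the first case, blowing up $(x,t,\nu^2)$ gives a model with nodes of thickness two. In the second, the curve is smooth in the coordinates $(x/t,t)$, and the punctures collide at the rate $\mu^2$. In both cases the monodromy is a product of squares of transvections, so it is trivial modulo $2$.

Each family is contracted to a point by a weighted scaling, and an equivariant finite \'etale cover of such a space is trivial. By purity of the branch locus, the monodromy group is generated by the nodal transvections, which are conjugate.

A class in $H^1(D)$ orthogonal to all vanishing cycles is thus invariant. It descends to the generic fibre, which has a rational point at infinity. The fibres over points of codimension one are integral, by Bertini. So after a twist by a function on the base, the class extends to the total space and comes from $H^1(P)$. This proves the first assertion.

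It remains to exclude symmetric groups. Take an irreducible member whose only singularity in $P$ is an ordinary triple point, with compactification $\overline D_0$. The family is versal there, so the triple point deforms to a triangle of nodes. Their cycles $\delta_1,\delta_2,\delta_3\in H^1(\overline D)$ are independent and pairwise orthogonal. Their span meets $H^1(\overline D_0)$ in the span of the $\delta_i+\delta_l$, obtained by regluing one branch.

The argument of the previous paragraph, over the strictly local base, shows that $H^1(\overline D_0)$ is the annihilator of the local vanishing cycles. So one of these pairs nontrivially with $\delta_1$, and hence with all three $\delta_i$. But a transposition commutes with at least one of any three disjoint transpositions.
\end{proof}

\subsection{A cover with two branch points}
Order the roots of $\varphi$. Let $\partial_1,\dots,\partial_N\in H^1_c(D_F)$ be the classes of the points at infinity. They span the radical. Let $X_F$ be the group of geometric isomorphism classes of double covers of $D_F$ with a trivialization of their norm to the $t$-line. It is an extension of $H^1(D_F)$ by $\F_2$. The natural map $\rho\colon H^1_c(D_F)\to X_F$ sends every $\partial_i$ to the generator of $\F_2$.

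\begin{lemma}\label{beta}
Let $k_v$ be a large finite field, and let $\varphi$ have distinct ordered roots in $k_v$. A proportion $\gg_N1$ of the $F\in\cB_\varphi(k_v)$ are admissible and have a rational $\beta\in X_F$ with ramification $\kappa$ at infinity. Its local class $\beta_\infty$ satisfies $Q_\infty(\beta_\infty)=0$.
\end{lemma}
\begin{proof}
Degenerating to $N$ lines writes each $\partial_i$ as a sum of $N-1$ orthogonal vanishing cycles. So in either case of Proposition \ref{mono}, the set of vanishing cycles is stable under adding $\partial_1+\partial_3$.

Let $\beta$ have ramification $\kappa$ and let $\delta$ be a vanishing cycle. One of $\delta$ and $\delta+\partial_1+\partial_3$ pairs nontrivially with $\beta$, and its transvection sends $\beta$ to $\beta+\rho(\delta)$. The possible $\beta$ form a torsor under the image of $\rho$, so they form one orbit. The pairs $(F,\beta)$ therefore form a geometrically irreducible cover of bounded degree, and Lang--Weil applies uniformly in $\varphi$.

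The class $\beta$ is Kummer at all finite places of $k_v(t)$, by Lemma \ref{kummer}. Reciprocity gives the last assertion.
\end{proof}

\section{The weight estimate}

Fix $m_0=m_0(n,r)$ so large that, for $m\geq m_0$, Proposition \ref{mono} holds for $\cB_m$ and $\cB_m^0$ with ranks large enough for Lemma \ref{inv}. Put $\eta=1/(100N^3m_0)$.

\subsection{A degeneration}\label{deg}
Fix the following data:
\begin{itemize}
\item a type $\sigma$ with $\deg E_\sigma\le\eta d$, and $M\otimes\Gamma$-torsors $a_w$ over $K_w$ for $w\in S$;
\item a place $v\notin S$ of degree $e\le\eta d$, with a uniformizer $t$ and a trivialization of $\cF$ there;
\item a pair $(F,\beta)$ over $k_v$ as in Lemma \ref{beta}.
\end{itemize}
The geometric points of $v$ are $t_1,\dots,t_e$, and an index $j$ refers to $t_j$.

Let $Y$ be the variety of $(f,\mu_0,\mu,\nu)\in A\times\Gm\times\mathrm{Res}_{k_v/k}(\A^2\setminus0)$ such that
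\[f\equiv\mu_0^2\cdot\sigma\bmod E_\sigma,\qquad f\equiv F(x,\mu^2t,\nu^2)\bmod(x,t)^{N+1},\]
and $D_f$ is smooth outside $S\cup\{v\}$. It is open in an affine bundle, hence smooth. It has the $\Gm$-action $(z^2\cdot f,z\mu_0,z\mu,z\nu)$. For $I\subset\{1,\dots,e\}$ let $Y_I$ be the locus where $\nu_j=0$ for all $j\in I$. Let $Y^0$ be the locus $\nu=0$. On $Y^0$ we regard $f$ as a point $f'$ of $A_{\cF(-v)}$, with reduction $\mu^2\cdot\varphi$ at $v$. All the $D_f$ are geometrically irreducible, since otherwise their components would meet outside $S\cup\{v\}$.

Near $\nu_j=0$ put $b=\nu_j/\mu_j$ and blow up $(t,b^2)$ in the base curve. This creates a node $tt'=b^2$. The substitution $x=\mu_j^2tx'$ turns the equation into $F(x',1,t')+t(\cdots)=0$. So $D_f$ acquires a model that is \'etale over the node. For $b=0$ it has the plane curve $F=0$ as a component, attached at $N$ nodes. Give all these nodes the stack structure $[\{zz'=b\}/\mu_2]$, with $t=z^2$ and $t'=z'^2$. On such twisted curves, $\Gamma$-torsors form a finite \'etale family \cite{ACV}.

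We thus get a finite \'etale cover $X\to Y$. It classifies $\Gamma$-torsors on the twisted curve $D_f\setminus S$, with isomorphisms to the $a_w$ on the punctured discs, such that the resulting local trivializations of the norm extend to a global one. Each nonempty fibre is a torsor under $\ker(\Nm\colon H^1_c(D_f\setminus S)\to H^1_c(C\setminus S))\otimes\Gamma$. Let $\cW$ be the local system of $\Ql$-valued functions on the fibres.

On $Y_{\{j\}}$, restriction to the plane curve gives $\rho_j\colon X\to X_F\otimes\Gamma$. Regluing at the nodes gives translations by the $\partial_i\otimes\gamma$. Let $\partial$ be the span of the $\partial_i$, and $\partial^+$ the span of the $\partial_i+\partial_l$. For $u=(\gamma,\xi)$, let $\pi_{j,u}$ be the projector of $\cW$ onto the functions $\phi$ that are supported on $\rho_j^{-1}(\beta\otimes\gamma)$ and satisfy
\[\phi(\alpha+\delta\otimes\gamma')=(-1)^{\la\beta,\delta\ra\xi(\gamma')}\phi(\alpha)\qquad(\delta\in\partial^+,\ \gamma'\in\Gamma).\]

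Choose algebraically independent $b_\gamma\in\Ql$ and put $\Sigma_j\phi(\alpha)=\sum_\gamma b_\gamma\phi(\alpha+\partial_3\otimes\gamma)$. Choose linear forms $l_u$ ($u\ne0$) on $\Omega=\Ql^{2^r-1}$, any $2^r-1$ of which are independent. Define, on $Y_{\{j\}}$,
\[\theta_j\colon\cW\otimes\Omega\to\bigoplus_{u\ne0}\pi_{j,u}\cW,\qquad\phi\otimes\omega\mapsto\big(l_u(\omega)\,\pi_{j,u}\Sigma_j\phi\big)_u.\]
Operators with different $j$ commute. So the $\theta_j$ make a commutative cube out of the local systems
\[\cV_I=\bigoplus_{(u_j\ne0)_{j\in I}}\Big(\prod_{j\in I}\pi_{j,u_j}\Big)\cW\otimes\bigotimes_{j\notin I}\Omega\qquad\text{on }Y_I.\]
Let $\cC$ be its total complex, with $\cV_I$ in degree $|I|$. It is $\Gm$-equivariant and defined over $k$, with Frobenius permuting the indices $j$ cyclically.

\begin{proposition}\label{weights}
All weights of $H^*(Y_{\bar k},\cC)$ are at least $e/2$.
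\end{proposition}

\subsection{Reduction to a linear subspace}
Choose a place $w_0$ such that $\cF^N(-E_\sigma-m_0v-w_0)$ has degree $\lfloor d/10N\rfloor$. Let $A'\subset A$ be the linear subspace of the $x^N+c$, with $c$ a section of this bundle. Every $c\ne0$ has a simple zero, and its multiple zeros have total multiplicity at most $d/2N$. Let $\psi\colon Y\to A$ be the projection and put $\cK=R\psi_*\cC$.

A sheaf is \emph{integral} if its Frobenius eigenvalues are algebraic integers. Higher direct images of integral sheaves on varieties over finite fields are integral (Deligne; see \cite{Zhe}). Let $k'$ be a finitely generated extension of $k$. Say that a Galois representation of $k'$ has \emph{level $\ge w$} if, after a finite extension, it is a successive extension of generic stalks of integral sheaves, each twisted by a constant character of weight at least $w$. Levels pass to subquotients and add under tensor products.

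\begin{lemma}\label{stalk}
At every scheme point of $A'\setminus0$, the stalk of $\mathcal H^i\cK$ has level $\ge2e-i$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{weights}]
Each $Y_I$ is smooth and each $\cV_I$ has finite monodromy. So $H^i(Y_I,\cV_I)$ has weights $\ge i$, and $H^i(Y,\cC)$ has weights $\ge i-e$. It suffices to show that for $i\le2e$ its weights are also $\ge2e-i$.

The complex $\cC[\dim Y]$ is perverse and $\psi$ is quasi-finite. So $\cK\in{}^pD^{\ge\dim Y}$. Restriction to a hyperplane lowers this bound by at most one \cite{BBD}. Moreover
\[\dim Y-\operatorname{codim}A'\ge\dim A'-N\deg E_\sigma-N^2e>2e.\]
Hence $H^i_{\{0\}}(A',\cK)=0$ for $i\le2e$. Since $\cK$ is equivariant for a contracting action, its cohomology on $A$ and on $A'$ both equal its stalk at $0$. Thus
\begin{equation}\label{lef}
H^i(Y,\cC)\hookrightarrow H^i(A'\setminus0,\cK)\qquad(i\le2e).
\end{equation}
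By Lemma \ref{stalk} and noetherian induction, $\mathcal H^b\cK$ on $A'\setminus0$ is a successive extension of integral sheaves twisted by constant characters of weight $\ge2e-b$. By integrality, the right side of \eqref{lef} has weights $\ge2e-i$.
\end{proof}

\subsection{Proof of Lemma \ref{stalk}}
Let $f_0=x^N+c$ be the given point and $k'$ its residue field. We work over $\overline{k'}$. All the objects below descend to a finite extension of $k'$. Let $A^{sh}$ be the strict henselization at $f_0$ and put $Y^{sh}=Y\times_AA^{sh}$. The stalk is $R\Gamma(Y^{sh},\cC)$. The curve $D_0=D_{f_0}$ is integral, and its singular points lie over the multiple zeros of $c$.

\medskip\noindent\textbf{Step 1: a product structure.}
Let $y$ be a zero of $c$ of multiplicity $m\ge2$, with local coordinate $t$. Let $a\le m$ be the coefficient of $E_\sigma$ if $y$ lies over $S$, let $a=N+1$ if $y$ lies over $v$, and let $a=1$ otherwise. Extracting an $N$-th root, we change the local trivialization of $\cF$ by a unit $\equiv1\bmod t^a$ so that $c$ becomes a polynomial in $t$ of degree less than $m+a$.

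Let $\Delta_y$ be the Weierstrass polynomial of $\Delta(f)$ at $y$, over $A^{sh}$. Let $f_y$ be the remainder of $f$ modulo $t^a\Delta_y^2$. It lies in the affine space $Z_y$ of polynomials of our shape with $t$-degree less than $a+2(N-1)m$. By Newton's lemma, $f$ and $f_y$ define isomorphic curves near $y$. They also satisfy the same congruence conditions.

At $f_0$ the quotient of the division is zero. So the differential of $f\mapsto(f_y)_y$ is truncation along a divisor of degree at most $d$, and it is surjective. Hence $A^{sh}\to\prod Z_y$ is essentially smooth, and $Y^{sh}$ is the pullback of a product $\prod_{j=0}^eU_j$. The factor $U_0$ accounts for $\mu_0$ and for the zeros not over $v$. For $j\ge1$, consider the affine space of equations
\begin{equation}\label{model}
F(x,\mu^2t,\nu^2)+c(t)+\sum_{i+l>N}g_{il}x^it^l
\end{equation}
lying in $Z_{t_j}$, with coordinates $\mu,\nu,g_{il}$. Then $U_j$ is the complement, in its strict henselization at the origin, of the nodal discriminant and of $\{\mu=\nu=0\}$.

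Let $\Phi_y$ be $H^1$ of the Milnor fibre over $y$. Vanishing cycles of isolated singularities commute with arbitrary base change (Deligne; see \cite{Org}). So $\Phi_y$ is pulled back from the corresponding factor. For a generic member $D$, the sequence
\[H^1(D_0)\to H^1(D)\to\bigoplus\Phi_y\to0\]
is exact because $D_0$ is integral. In particular the $\Phi_y$ are unramified on the $U_j$, and once they are trivialized, the monodromy on $X$ is a $2$-group.

Let $\widetilde U_j\to U_j$ be the splitting covers of the $\Phi_y$, taken componentwise on $U_0$. Smooth base change and the K\"unneth formula identify the cohomology of the resulting cover of $Y^{sh}$ with $\bigotimes H^*(\widetilde U_j)$. Apply this to $H^1(-,\F_2)$. Replacing each $\widetilde U_j$ by its maximal elementary abelian $2$-cover then replaces the $2$-group by its Frattini subgroup. After finitely many steps $X$ is trivial. We keep the name $\widetilde U_j$ for the final covers. Their groups $G_j$ are extensions of the monodromy groups of the $\Phi_y$ by $2$-groups.

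\medskip\noindent\textbf{Step 2: for $j\ge1$, $H^1(\widetilde U_j,\Ql)$ has level $\ge1$.}
Rescale $x,\mu,\nu$ so that $c=t^m+\cdots$. Here $m\ge m_0$. Give $\mu$ weight $m-N$, give $\nu$ weight $m$, and give $g_{il}$ weight $2\max(1,mN-im-lN)$. Form the weighted blow-up of the origin, as a stack. Its standard $\Gm$-torsor has a scaling coordinate $\tau$, and the exceptional divisor $\Xi=\{\tau=0\}$ is $(\cB_m\times\text{affine space})\setminus0$.

Substitute $(\tau^{2m}x,\tau^{2N}t)$ for $(x,t)$. At $\tau=0$, equation \eqref{model} becomes the corresponding member of $\cB_m$, taken in all of $\A^2$. Call this curve the \emph{tail}. In the other chart, $t=z^N$, $x=z^mx'$ and $\tau^2=zz'$, the equation is $x'^N+1\equiv0\bmod(z,z')$. So the tail is attached by nodes at its points at infinity, and no other singular point comes near them. By proper base change, $\Phi_{t_j}$ is unramified along $\Xi$ and restricts to $H^1$ of the tail.

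Let $\Xi^\circ$ be the locus where $(\mu,\nu)\ne0$ and the tail is smooth for $t\ne0$. Outside codimension two, its complement in $\Xi$ is the nodal divisor, along which the boundary of $U_j$ has normal crossings. The inertia groups of $\widetilde U_j$ there are $2$-groups, hence tame.

Let $\mathcal P$ be the restriction to $\Xi$ of the derived direct image of $\Ql$ from $\widetilde U_j$. Proper base change and the Gysin sequence give
\[H^1(\widetilde U_j)=H^1([\Xi/\Gm],\mathcal P)\hookrightarrow H^1(\Xi,\mathcal P).\]
As $\mathcal P\in{}^pD^{\ge\dim\Xi}$, removing a set of codimension two is injective on $H^1$. On the remaining set, $\mathcal P$ is the derived direct image of its restriction to $\Xi^\circ$, by Abhyankar's lemma. So $H^1(\widetilde U_j)$ embeds in $H^1(\Xi^\circ,\mathcal P)$.

On $\Xi^\circ$ we have $\mathcal H^0\mathcal P=\mathcal L$ and $\mathcal H^1\mathcal P=\mathcal L(-1)$, for a local system $\mathcal L$ with finite monodromy. That monodromy is a $2$-group on the splitting cover of $H^1$ of the tail, which is defined over $\bar k$. Covers with $2$-groups are insensitive to extension of the algebraically closed ground field. So $\mathcal L$ is trivialized on a smooth variety defined over a finite field. Hence $H^1(\Xi^\circ,\mathcal L)$ has level $\ge1$ and $H^0(\Xi^\circ,\mathcal L(-1))$ has level $\ge2$.

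\medskip\noindent\textbf{Step 3: the invariants.}
Fix $j\ge1$ and a geometric base point of $Y^{sh}$ on $Y^0$. Write $X$ and $W$ for the fibres there, and drop $j$ from $\rho,\pi,\Sigma$. Let $\widetilde U_j'$ be the component of $\{\nu=0\}\subset\widetilde U_j$ through a lift of the base point, and let $G_j'$ be its stabilizer. We claim that
\begin{equation}\label{iso}
\theta_j\colon W^{G_j}\otimes\Omega\xrightarrow{\ \sim\ }\bigoplus_{u\ne0}(\pi_uW)^{G_j'}.
\end{equation}

Let $V=\Phi_{t_j}^*\subset H^1_c(D\setminus S)$. By Step 2 it is $H^1_c$ of the tail, and the vanishing cycles of $\cB_m$ and $\cB_m^0$ map to vanishing cycles for $G_j$ and $G_j'$. Since $D_0$ is integral, the relative dualizing sheaf over $A^{sh}$ has a square root. Its quadratic form \cite{Mum} is invariant under monodromy. It restricts to a form $Q$ on $V$ that is invariant under the local monodromy of $Z_{t_j}$ and equals $1$ on vanishing cycles.

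By purity, $G_j$ is generated by nodal inertia. Proposition \ref{mono} and the Picard--Lefschetz formula show that it acts on $X$ through the group generated by the $T_\delta$, for all roots $\delta$ of $V$.

For $\nu=0$ the tail is the union of the plane curve and a member $D'$ of $\cB_m^0$. This gives an exact sequence $H^1_c(D')\to V\to H^1(D_F)\to0$. The last map is onto because any even set of nodes is the branch set of a cover of the compactification of $D'$. Let $V_1=H^1_c(D_F)\subset V$, and let $V_0\subset V$ be the span of the vanishing cycles of $\cB_m^0$. By Proposition \ref{mono}, $V_1^\perp=V_0+\F_2\partial_3$, and $G_j'$ contains $T_\delta$ for all roots $\delta$ of $V_0$. Since $G_j'$ preserves $\rho$, we have $\rho(V_0)=0$, whereas $\rho(\partial_3)\ne0$. Therefore
\begin{equation}\label{lin}
\rho\colon V/V_0\xrightarrow{\sim}X_F,\qquad\partial^+\subset V_0,\qquad V_0+V_1=\partial^\perp,\qquad\partial\hookrightarrow V^*.
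\end{equation}
The monodromy around $\nu^2=0$ in $Z_{t_j}$ is $\prod T_{\partial_i}$, and it preserves $Q$. So $\sum_i\la\delta,\partial_i\ra(Q(\partial_i)+1)=0$ for all $\delta\in V$. Every even vector occurs as $(\la\delta,\partial_i\ra)_i$. Hence the $Q(\partial_i)$ are equal, and $Q(\partial^+)=0$.

The operators $\pi_u$ and $\Sigma$ commute with $R(\delta,u')$ for $\delta\in V_0$. If $u\notin\Lambda$, choose $u'\in\Lambda$ with $[u,u']=1$. Then $R(\partial_1+\partial_3,u')$ acts on $\pi_uW$ by $-1$, so $(\pi_uW)^{V_0\otimes\Lambda}=0$. We will show that
\begin{equation}\label{piece}
\pi_u\Sigma\colon W^{V\otimes\Lambda}\xrightarrow{\sim}(\pi_uW)^{V_0\otimes\Lambda}\qquad(u\in\Lambda).
\end{equation}
Granting this, Lemma \ref{inv} and the choice of the $l_u$ show that $\theta_j$ maps $W^{G_j}\otimes\Omega$ isomorphically onto the invariants of the root transvections of $V_0$. Its image is fixed by $G_j'$, so \eqref{iso} follows.

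Lift $\beta$ to $\tilde\beta\in V$. For $u\in\Lambda$, the operator $R(\tilde\beta,u)$ fixes $W^{V\otimes\Lambda}$, commutes with $\Sigma$ and $V_0\otimes\Lambda$, and conjugates $\pi_0$ to $\pi_u$. So we may take $u=0$ in \eqref{piece}. Since the $b_\gamma$ are generic, it is enough to find one specialization of them that works. Split $\Gamma$ into the image of $\Lambda$ and a complement. The problem becomes the tensor product of the following two cases.

\emph{Case 1: $\Lambda\to\Gamma$ is bijective.} Take $\Sigma=1$. The source has one dimension for each orbit of $V\otimes\Gamma$ on $X$, spanned by a function nowhere zero on that orbit. The target has one dimension for each orbit of $V_0\otimes\Gamma$ on $\rho^{-1}(0)$. The map is restriction, and the orbits correspond bijectively by \eqref{lin}.

\emph{Case 2: $\Lambda=\Gamma^*$.} Take all $b_\gamma=1$. The source consists of the functions on $X_1=\{\alpha:\alpha\perp V\}$. The target consists of the functions on $X_2/(\partial^+\otimes\Gamma)$, where $X_2=\{\alpha:\alpha\perp V_0,\ \rho(\alpha)=0\}$. For $\alpha\in X_1$, exactly one $\alpha+\partial_3\otimes\gamma$ lies in $X_2$. Conversely, $\alpha\in X_2$ is orthogonal to $V_0+V_1=\partial^\perp$, so exactly one of its translates by $\partial\otimes\Gamma$ lies in $X_1$. Up to a nonzero scalar, the map is induced by this bijection.

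\medskip\noindent\textbf{Step 4: conclusion.}
Consider the spectral sequence with $E_1^{a,b}=\bigoplus_{|I|=a}H^b(Y^{sh}\cap Y_I,\cV_I)$. By Step 1, the term for $I$ is the sum, over $b_0+\dots+b_e=b$, of the invariants of
\[\cV_I\otimes H^{b_0}(\widetilde U_0)\otimes\bigotimes_{j\notin I}H^{b_j}(\widetilde U_j)\otimes\bigotimes_{j\in I}H^{b_j}(\widetilde U_j')\]
under $G_0\times\prod_{j\notin I}G_j\times\prod_{j\in I}G_j'$. The differential $d_1$ preserves $(b_0,\dots,b_e)$.

If $b_j=0$ for some $j\ge1$, then $d_1$ is an isomorphism in the direction $j$. This follows from \eqref{iso}, which commutes with the groups and projectors of the other indices. So only terms with $b_1,\dots,b_e\ge1$ survive.

All the factors are integral, and by Step 2 each $j\notin I$ with $b_j=1$ contributes level $1$. The number of these $j$ is at least $\sum_{j\ge1}(2-b_j-1_{j\in I})\ge2e-a-b$. \qed

\section{Counting points}

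We use Bombieri's theorem \cite{Bom}: the zeta function of a system of $b$ equations of degree at most $\delta$ in $a$ unknowns has at most $(4\delta+9)^{a+b}$ zeros and poles. Call a system \emph{small} if $a$ and $b$ are $O(d)$ and $\delta$ is bounded. The bound is then $B^d$.

\subsection{Comparison of two averages}
Let $\sigma,v,F$ be as in \S\ref{deg}. Let $\E^*$ be the mean over $\mu,\nu\in k_v^\times$ and $f\in A_\cF(k)$ with $f\equiv F(x,\mu^2t,\nu^2)\bmod(x,t)^{N+1}$. Let $\E^0$ be the mean over $\mu\in k_v^\times$ and $f'\in A_{\cF(-v)}(k)$ with reduction $\mu^2\cdot\varphi$. A subscript $\sigma$ adds the condition of congruence to $\sigma$.

\begin{proposition}\label{compare}
We have
\[(2^r-1)\,\E^*_\sigma\big[1_{f\in\sigma}\,s_S(f)^r\big]-(4^r-1)\,\E^0_\sigma\big[1_{f'\in\sigma}\,\chi(f')s_S(f')^r\big]=O\big(B^d(q^{-e/4}+\vartheta_\sigma)\big),\]
where $\vartheta_\sigma$ is the probability under $\E^0_\sigma$ that $J_{f'}[2](K)\ne0$.
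\end{proposition}
\begin{proof}
\emph{The trace formula.} Let $h\equiv1\bmod2e$ and put $\cW_u=\prod_j\pi_{j,u}\cW$ on $Y^0$. Take the trace of $\mathrm{Frob}^{-h}$ on $H^*(Y,\cC)$. Frobenius acts on the indices by an $e$-cycle. So only $I=\emptyset$, and the full set $I$ with all $u_j$ equal, contribute. The first has trace $2^r-1$ on $\Omega^{\otimes e}$. The second has sign $(-1)^e(-1)^{e-1}=-1$. By Poincar\'e duality and Proposition \ref{weights},
\[n_h:=\frac{2^r-1}{q^{h(\dim Y-1)}}\sum_{Y(k_h)}\tr\cW-\frac1{q^{h(\dim Y^0-1)}}\sum_{Y^0(k_h)}\sum_{u\ne0}\tr\cW_u=O(q^{-he/4}),\]
with a constant independent of $h$ but not yet controlled in $d$. Here we use equivariance to sum only over points with $\mu_0=1$. We also omit the points with $\mu\nu=0$ from the first sum, which changes $n_h$ by $O(q^{-he})$.

\emph{The traces.} At a point of the first sum for $h=1$, $\tr\cW$ is $\prod_{w\in S}|H^0(K_w,M\otimes\Gamma)|/|\Gamma|$ times the number of classes in $H^1(K,M\otimes\Gamma)$ that are even outside $S$ and equal to $a_w$ at $S$.

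On $Y^0$, a point of $X$ with all $\rho_j=\beta\otimes\gamma$ consists of a torsor $\alpha$ on the main component, with ramification $\kappa\otimes\gamma$ at $v$, and a gluing. The gluings form a torsor under $J_{f'}[2]\otimes\Gamma$ over $k_v$, of class $\alpha_v-\beta_v\otimes\gamma$. Here $\beta_v$ is $\beta_\infty$ transported by $t'\mapsto t$. So $\tr\cW_u$ is the same constant times $\sum_\alpha(-1)^{\xi(\lambda(\alpha))}$.

The two hyperelliptic curves involved have the same good reduction $y^2=\varphi(x)$. The $4$-torsion of their theta groups is finite \'etale, hence determined by that reduction. So $Q_v(\beta_v)=Q_\infty(\beta_\infty)=0$. Now sum over the at most $B^d$ families $(a_w)$ that map to Kummer classes, and apply Lemma \ref{markov} and the proof of \eqref{sS}. It remains to prove
\begin{equation}\label{n1}
n_1=O(B^dq^{-e/4}).
\end{equation}

\emph{Small systems.} On $Y^0$, add $v$ to $S$ and separate the classes according to $\alpha_v$. Since $h$ is prime to $2e$, the set of local classes at $v$ does not depend on $h$. Then $n_h$ is a combination of boundedly many normalized counts $\#X(k_h)$, where $X$ now classifies torsors with prescribed local structure on an untwisted curve. We describe each count by a small system.

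First, let $s_i$ be boundedly many unknown sections of fixed line bundles of degree $O(d)$. Fix two sections $m_1,m_2$ without common zero of a line bundle of large degree $O(d)$. The equations $\sum_i a_{li}s_i=m_l$ are soluble if and only if the $s_i$ have no common zero. By the Koszul complex, the number of solutions is then a fixed power of $q^h$. So the condition ``no common zero'' may be used in our systems.

The first unknowns are $f,\mu^{\pm1},\nu^{\pm1}$, or $f',\mu^{\pm1}$. Take sections $z_1,z_2$ of $\cF$ (or $\cF(-v)$) without common zero. The singular scheme of $D_f$ is cut out by $\partial f/\partial x$ and the two polynomials $\sum_i(z_l\,dc_i-ic_i\,dz_l)x^{N-i}$. Its Fitting ideal on $C$ is generated by boundedly many minors, and its part at $S$ is fixed. Smoothness outside $S$ says that the minors, divided by that part, have no common zero.

For each of the $r$ coordinates, represent $a_w$ by a pair $(g_w,y_w)$ in which $g_w$ has valuations $0$ or $1$. At one place of $S_0$, multiply $g_w$ by an even power of a uniformizer to give it a pole of large degree $O(d)$, and adjust $y_w$ accordingly. Take unknowns $(g,y)$, regular outside $S$, with $\Nm g=y^2$ and with $g/g_w$ and $y/y_w$ equal to $1$ at all places above $S$.

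These last conditions are affine linear and independent of $f$. Indeed, the Newton isomorphism is the identity modulo $w^{o_w+3}$ in the monomial bases, and $w^{o_w}$ multiplies the normalization into $\mathcal O_w[x]/f$. At $v$, we express them by adding the roots of $f'$ modulo $t^2$ as unknowns.

A pair $(g,y)$ that is even outside $S$ defines a point of $X$ for that coordinate. By Riemann--Roch on the normalization of $D_f$, every point arises from the same power of $q^h$ of pairs.

To detect evenness, let $\mathcal I$ be the sheaf of functions $z$ on $D_f$ with $g\mid z^2$ outside $S$, viewed as a bundle of rank $N$ on $C$. Its index in $\mathcal O_{D_f}$ is at least the part of $\dv y$ outside $S$, with equality exactly when $g$ is even. Fix $\cM$ of degree $O(d)$ such that the sections of $\mathcal I\otimes\cM$ always surject onto every divisor of degree at most $d$. Take $2N$ unknown sections of $\mathcal I\otimes\cM$, together with the quotients $z^2/g$. Require their maximal minors, divided by that part of $\dv y$, to have no common zero. This holds exactly when $g$ is even and the sections generate $\mathcal I\otimes\cM$.

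The probability that $2N$ random sections generate is
\begin{equation}\label{gen}
\prod_{i=N+1}^{2N}\zeta_{C\otimes k_h}(i)^{-1}+O(B^dq^{-hd/N}).
\end{equation}
To see this, apply inclusion--exclusion over the reduced divisors of degree at most $d$. It is exact unless the sections fail to generate along a reduced divisor $E$ of larger degree. Tuples that generate nowhere have probability $O(q^{-h(N+1)d})$, as one place of degree $d$ shows, and so do not matter. For the others, some determinant of $N$ sections is nonzero, which leaves at most $B^d$ choices of $E$. One of the other $N$ sections then lies in the span of its predecessors along a subdivisor of $E$ of degree at least $d/N$. For each subdivisor this has probability at most $q^{-hd/N}$.

\emph{Conclusion.} Let $\zeta_h$ be the $r$-th power of the product in \eqref{gen}. By Bombieri's theorem,
\[\zeta_hn_h=\sum_ie_i\alpha_i^h+O(B^dq^{-hd/N})\qquad\text{with}\quad\sum|e_i|=O(B^d).\]
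The sum is $O(q^{-he/4})$ along the progression $h\equiv1\bmod2e$. Group its terms by the value of $\alpha_i^{2e}$. By linear independence of exponentials, every group with $|\alpha_i|>q^{-e/4}$ vanishes on the whole progression. Taking $h=1$ gives \eqref{n1}.
\end{proof}

\subsection{Root numbers}
Let $w(J_f)$ be the root number.

\begin{proposition}\label{root}
If $\deg E_\sigma\le\eta d$, then the mean of $1_{f\in\sigma}\,w(J_f)(-1)^{\sq_S(f)}$ over $f\equiv\sigma$ is negligible.
\end{proposition}
\begin{proof}
Define $Y$ as before but with no condition at $v$, so that $D_f$ is smooth outside $S$. Let $\mathcal H_f\to C\setminus S$ be the proper model of $y^2=f$. It is a smooth surface. The Swan conductors at $S$ are those of $J_f[2]$, so they are constant on $Y$. By \cite{Lau}, the image of $H^2_c(\mathcal H_f,\Ql(1))$ in $H^2(\mathcal H_f,\Ql(1))$ is a lisse orthogonal sheaf on $Y$.

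Its stalk is the sum of the cohomology group defining $L(J_f,s)$ and one line for each reducible geometric fibre. The reducible fibres lie over the places where $f$ is a square, and their two components are rational over those places. So the determinant $\mathcal D$ of this sheaf is a quadratic character with trace $w(J_f)(-1)^{\sq_S(f)}$, up to a constant sign. By Picard--Lefschetz, $\mathcal D$ is ramified along the nodal divisor.

Choose $v$ of degree $e=\lfloor\eta d\rfloor$ and define $A'$ as before. In Step 1, $U_j$ is now the complement of the discriminant in the henselization of $Z_{t_j}$. By K\"unneth, $\mathcal D$ on $Y^{sh}$ is an exterior product of characters, nontrivial on $U_1,\dots,U_e$. So $R\psi_*\mathcal D$ on $A'\setminus0$ lies in degrees $\ge e$. The proof of \eqref{lef} gives $H^i(Y,\mathcal D)=0$ for $i<e$.

The slice $\mu_0=1$ of $Y$ carries an affine bundle that is smooth, affine and defined by a small system, as above. On every linear section of it, $\mathcal D$ has the same Euler characteristic as the constant sheaf, because $q$ is odd. By Bombieri this is at most $B^d$ in absolute value. The affine weak Lefschetz theorem bounds the total Betti number by twice the sum of these absolute values over a generic flag (the argument of \cite{Kat}). The trace formula now gives the bound $O(B^dq^{-e/2})$.
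\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{main1}}
Use Lemma \ref{exc} with $\eta'=\eta/10$, and take $e=\lfloor\eta d/40N^3\rfloor$. If $f$ is not exceptional, every type $\sigma\ni f$ with $c_z(\sigma)\ne0$ has $\deg E_\sigma\le\eta d$. The conditions at $v$ have probability at least $q^{-N^2e}$. So exceptional polynomials remain negligible under $\E^*$ and $\E^0$.

Multiply Proposition \ref{compare} by $c_{2^r}(\sigma)$ and by the probability that $f\equiv\sigma$. Sum over the types with $\deg E_\sigma\le\eta d$ and $v\notin S$. The absolute values of the multipliers sum to at most $B^d$, since each $f$ is congruent to at most $2^{N(N-1)d}$ types with $c_{2^r}(\sigma)\ne0$. By \eqref{sS} and \eqref{sieve}, up to a negligible error,
\begin{equation}\label{step}
\E^*\big[s(f)^r\big]=(2^r+1)\,\E^0\big[\chi(f')s(f')^r\big].
\end{equation}
Average this uniformly over $\cF\in\Pic^d(C)$, over the places $v$ of degree $e$, over the ordered tuples of distinct roots in $k_v$ with sum zero, and finally over the forms $F$ provided by Lemma \ref{beta}.

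On the left we obtain the mean of $s(f)^r$ against the average over $v$ of certain densities $\omega_v(f)$. Each $\omega_v$ has mean $1$, is bounded by Lemma \ref{beta}, and depends only on the $N$-jet of $f$ at $v$. The $\omega_v$ are pairwise independent, so their average has variance $O(eq^{-e})$. The left side is therefore $M_r(d)$, up to a negligible error.

On the right, $\cF(-v)$ is uniform in $\Pic^{d-e}(C)$, and
\[\chi(f')s(f')^r=s(f')^{r-1}\sum_{\alpha\in\Sel_2(J_{f'})}(-1)^{\lambda(\alpha)}.\]
Fix a non-exceptional $f'$, with splitting field $K'$. The pairs consisting of $v$ and an ordering of the roots of $f'$ in $k_v$ are the places of degree $e$ of $K'$, with $O(dq^{e/2})$ exceptions. At such a place, $(-1)^{\lambda(\alpha)}$ is the value of the quadratic character $\la\alpha|_{K'},\kappa\ra$.

If $\alpha|_{K'}\ne0$, then it is an $\mathfrak S_N$-equivariant surjection onto the irreducible module $J_{f'}[2]$. It remains surjective geometrically, since $\mathfrak S_N$ acts trivially on constant extensions. The character is then geometrically nontrivial, and its sum is $O(dq^{e/2})$ by Weil's bound.

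The classes with $\alpha|_{K'}=0$ lie in $H^1(\mathfrak S_N,J_{f'}[2])$. Restriction from $\mathfrak S_N$ to $\mathfrak S_{N-1}$ is bijective on $H^i(-,\F_2)$ for $i\le2$. So Shapiro's lemma gives $H^1(\mathfrak S_N,\F_2^N/\F_2)=0$, and $H^1(\mathfrak S_N,J_{f'}[2])$ has order $2$. Its generator is $g\mapsto gP-P$, with $P$ a Weierstrass point. This is the Kummer class of $2(P-\infty')=\infty-\infty'$, so it is a Selmer class.

Exactly two classes $\alpha$ therefore contribute, and \eqref{step} becomes
\[M_r(d)=2(2^r+1)M_{r-1}(d-e)+O(B^dq^{-\varepsilon d}).\]
For $q\ge B^{2/\varepsilon}$ the error is $O(q^{-\varepsilon d/2})$. Since $M_0=1$, induction gives $M_r(d)=2^r\prod_{i=1}^r(2^i+1)+O(q^{-\varepsilon d})$.

Every pair $(\cF,f)$ is uniquely a minimal pair twisted by an effective divisor. A curve $H$ comes from $(q-1)/|\mathrm{Aut}(H,\infty)|$ minimal pairs \cite[\S1]{Dao}. So passing to curves divides the generating series in $d$ by $(q-1)Z_C(z)$, where $Z_C$ is the zeta function. The coefficients of $1/Z_C$ are $O(q^d)$, while the number of pairs grows like $q^{(2+\dots+N)d}$. The main terms for $r$ and for $0$ are thus multiplied by the same nonzero constant, and the power saving is kept. Summing over heights finishes the proof. \qed

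\subsection{Proof of Theorem \ref{main2}}
The root number gives the parity of the $2^\infty$-Selmer corank \cite{TY}. The Cassels--Tate pairing is alternating because $H$ has a rational point \cite{PSt}. So $w(J_f)=(-1)^{\dim\Sel_2(J_f)}$ whenever $J_f[2](K)=0$. Combine Proposition \ref{root}, Lemma \ref{exc} and \eqref{sieve} with $z=-1$, and pass to minimal pairs as above. The mean of $(-1)^{\dim\Sel_2(H)}$ is then $O(q^{-\varepsilon d})$ for $q$ large in terms of $n$.

Let $a_i$ be the predicted probabilities. They satisfy $\sum a_i2^{ir}=\prod_{j=1}^r(2^j+1)$ and $\sum(-1)^ia_i=0$ \cite[Proposition 2.6]{PR}. Take any sequence of triples $(q,C,d)$ with $q\to\infty$ and $d$ sufficiently large in terms of $(q,C)$. Along a subsequence, the law of $\dim\Sel_2-1$ converges to some $(p_i)_{i\ge0}$. By Theorem \ref{main1} and the previous paragraph, $(p_i)$ satisfies the same identities as $(a_i)$.

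So $G(z)=\sum(p_i-a_i)z^i$ is entire and vanishes at $-1$ and at $1,2,4,\dots$. On the circle $|z|=\frac34\cdot2^r$ we have
\[|G(z)|\ll2^{r(r+1)/2},\qquad\prod_{j\ge0}|1-2^{-j}z|\gg(3/4)^r\,2^{r(r+1)/2}.\]
Hence $G(z)/\prod_{j\ge0}(1-2^{-j}z)$ is an entire function of growth $O(|z|^{1/2})$, so it is constant. It vanishes at $-1$. Thus $p_i=a_i$ for all $i$. \qed

\end{document}
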